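\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\UW}{UW}
\DeclareMathOperator{\intt}{int}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}

\title[Complete aspherical manifolds of positive scalar curvature]{Complete aspherical manifolds of positive scalar curvature with quadratic decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Scalar curvature, quadratic decay, aspherical manifold, Urysohn width, homological dimension.}

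\begin{document}

\begin{abstract}
We determine the homotopy types of complete aspherical manifolds of uniformly positive scalar curvature in every dimension $n\geq 5$. An aspherical $n$-manifold has such a homotopy type exactly when its fundamental group has homological dimension at most $n-3$. No finiteness is assumed on the group or on the ends. The answer is the same for positive scalar curvature with $C$-quadratic decay, for any $C$ above the optimal value $\frac{n-1}{n}$. For manifolds that are simply connected at infinity on contractible curves, the criterion holds up to diffeomorphism and is equivalent to a decomposition as an increasing union of handlebodies. The obstruction follows from a curvature-free theorem on the growth of Urysohn width, combined with the recent solution of Gromov's width conjecture. We also construct a continuum of contractible $4$-manifolds of uniformly positive scalar curvature, none of which is simply connected at infinity.
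\end{abstract}

\maketitle

\section{Introduction}

Which manifolds carry a complete metric of positive scalar curvature? Since the work of Schoen--Yau and Gromov--Lawson, the main test case for this question has been the class of \emph{aspherical} manifolds, those with contractible universal cover. Unless stated otherwise, manifolds in this paper are smooth, connected and without boundary.

In the closed case, no aspherical manifold carries such a metric. This is due to Gromov--Lawson \cite{GL83} in dimension $3$, and to Chodosh--Li \cite{CL24} and Gromov \cite{Gro20} in dimensions $4$ and $5$. In general it follows from the recent proof of Gromov's width conjecture \cite{OAI26}.

Open aspherical manifolds can behave in either way. The manifold $\R^3\times\T^{n-3}$ has a complete metric of uniformly positive scalar curvature, while $\R^2\times\T^{n-2}$ has none \cite{GL83}. Block--Weinberger \cite{BW99} located the dividing line among arithmetic locally symmetric manifolds: such a metric exists exactly when the $\Q$-rank is at least $3$. Hanke--Pape--Schick \cite{HPS15} developed index obstructions carried by submanifolds of codimension two. The purpose of this paper is to locate the dividing line among all aspherical manifolds, allowing the curvature to decay.

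\begin{definition}
Let $M$ be a complete Riemannian manifold and let $x\in M$. Its scalar curvature is \emph{uniformly positive} if $\inf\scal>0$. It has \emph{at most $C$-quadratic decay} if $\scal(y)>C/d(x,y)^2$ for all $y$ outside a compact set.
\end{definition}

In dimension three, the following theorem was proved by Balacheff, Gil Moreno de Mora Sard\`a and Sabourau for $C>64\pi^2$, and then by Chen with the optimal constant. It extends results of Gromov \cite{Gro23} and Wang \cite{Wan23} on uniformly positive scalar curvature.

\begin{theorem}[\cite{BGS24,Che25}]\label{th:three}
A complete orientable $3$-manifold whose scalar curvature is positive, with at most $C$-quadratic decay for some $C>\frac23$, is a possibly infinite connected sum of spherical manifolds and copies of $\Sp^2\times\Sp^1$.
\end{theorem}

The only aspherical manifold on this list is $\R^3$. In higher dimensions the list is much longer, and we need three notions to describe it. The last one was introduced in \cite{BGS24}.

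\begin{definition}\leavevmode
\begin{enumerate}
\item The \emph{homological dimension} $\hd(G)$ of a group $G$ is the supremum of the integers $k$ such that $H_k(G;\Lambda)\neq0$ for some $\Z G$-module $\Lambda$.
\item A \emph{thin handlebody} is a compact $n$-manifold with boundary built from handles of index at most $n-3$. A manifold is an \emph{increasing union of thin handlebodies} if it equals $\bigcup_j V_j$, where each $V_j$ is a thin handlebody and $V_j\subset\intt V_{j+1}$.
\item A manifold $M$ is \emph{simply connected at infinity on contractible curves} if each compact set $K$ lies in a compact set $L$ such that the loops of $M-L$ which are contractible in $M$ are contractible in $M-K$.
\end{enumerate}
\end{definition}

Our main result is the following classification.

\begin{theorem}\label{th:main}
Let $M$ be an aspherical $n$-manifold with $n\geq5$. The following are equivalent.
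\begin{enumerate}
\item $M$ is homotopy equivalent to a complete $n$-manifold of positive scalar curvature with at most $C$-quadratic decay for some $C>\frac{n-1}{n}$.
\item $M$ is homotopy equivalent to a complete $n$-manifold of uniformly positive scalar curvature.
\item $\hd(\pi_1(M))\leq n-3$.
\item $M$ is homotopy equivalent to an increasing union of thin handlebodies of dimension $n$.
\end{enumerate}
If $M$ is simply connected at infinity on contractible curves, the same holds with ``diffeomorphic'' in place of ``homotopy equivalent''.
\end{theorem}

The equivalence of (1) and (2) is a theorem of Wang--Zhu \cite{WZ26}. What we prove is their equivalence with (3) and (4). The constant $\frac{n-1}{n}$ cannot be lowered; see Section~\ref{se:examples}.

An arithmetic manifold of $\Q$-rank $q$ has $\hd(\pi_1)=n-q$ \cite{BS73}, so (3) reduces to the Block--Weinberger condition in that case. In general, the failure of (3) need not come from a submanifold, and no spin condition or hypothesis of Novikov type is involved. For infinitely generated groups, it matters that the dimension in (3) is homological. For example, $\Z[\frac12]\times\Z^{n-4}$ occurs in dimension $n$, although its cohomological dimension is $n-2$.

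After multiplication by a line, no hypothesis at infinity is needed.

\begin{corollary}\label{co:product}
Let $N$ be an aspherical $m$-manifold with $m\geq4$. Then $N\times\R$ admits a complete metric of uniformly positive scalar curvature if and only if $\hd(\pi_1(N))\leq m-2$.
\end{corollary}

The obstruction also holds in dimension four, and it passes to dominating manifolds. In particular it survives locally finite connected sums with closed oriented manifolds. Say that $M$ \emph{dominates} $A$ through a proper map $f:M\to A$ of $n$-manifolds if either both are oriented and $f$ has degree one, or $f$ is the identity.

\begin{theorem}\label{th:obstruction}
Let $M$ be a complete $n$-manifold, $n\geq4$, of positive scalar curvature with at most $C$-quadratic decay for some $C>\frac{n-1}{n}$. If $M$ dominates an aspherical manifold $A$, then $\hd(\pi_1(A))\leq n-3$.
\end{theorem}

In \cite{BGS24}, curvature enters only through the growth of the fill radius. We follow this plan, with Urysohn width in place of the fill radius.

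\begin{definition}
The \emph{Urysohn $k$-width} $\UW_k(Z)$ of a metric space $Z$ is the infimum of the numbers $w$ such that $Z$ has a continuous map to a simplicial complex of dimension at most $k$ whose fibres have diameter at most $w$. Subsets of a Riemannian manifold carry the ambient distance.
\end{definition}

\begin{theorem}\label{th:general}
Let $M$ be a complete Riemannian $n$-manifold, $n\geq3$, which dominates an aspherical manifold $A$. Let $p:\hat M\to M$ be the pullback of the universal cover of $A$, and fix $x\in M$. Suppose that, for some $c<1$ and for arbitrarily large $R$,
\begin{equation}\label{eq:width}
\UW_{n-2}\big(p^{-1}(B(x,R))\big)\leq cR.
\end{equation}
Then $\hd(\pi_1(A))\leq n-3$.
\end{theorem}

This statement fails for every $c>1$.

A key step in \cite{BGS24} is that the $3$-manifolds considered there are automatically simply connected at infinity on contractible curves. In dimension four, Chodosh--Maximo--Mukherjee \cite{CMM24} proved that if the interior of a \emph{compact} contractible manifold has a complete metric of uniformly positive scalar curvature, then it is homeomorphic to $\R^4$. We show that compactness is essential in their theorem.

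\begin{theorem}\label{th:contractible}
For every $n\geq4$, there is a continuum of pairwise non-homeomorphic contractible $n$-manifolds which admit complete metrics of uniformly positive scalar curvature and are not simply connected at infinity.
\end{theorem}

The fundamental group, on the other hand, is very restricted in dimension four.

\begin{corollary}\label{co:four}
Let $M$ be a complete aspherical $4$-manifold of positive scalar curvature with at most $C$-quadratic decay for some $C>\frac34$. Then $\hd(\pi_1(M))\leq1$, and every finitely presented subgroup of $\pi_1(M)$ is free. Conversely, every countable locally free group is the fundamental group of a complete aspherical $4$-manifold of uniformly positive scalar curvature.
\end{corollary}

This settles dimension four for finitely presented groups. For arbitrary groups, it would remain to know that groups of homological dimension one are locally free. We do not address this algebraic question, nor the classification when $C\leq\frac{n-1}{n}$.

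\medskip

Section~\ref{se:curvature} states the two analytic results that we quote. Section~\ref{se:cohomology} turns the width bound into a vanishing property for cohomology with compact supports. Section~\ref{se:dimension} identifies this property with a bound on the homological dimension, which proves Theorems~\ref{th:general} and~\ref{th:obstruction}. Sections~\ref{se:exhaustion} and~\ref{se:homotopy} produce the exhaustions by handlebodies, and Section~\ref{se:surgery} produces the metrics. The classification is proved in Section~\ref{se:proof}. Section~\ref{se:examples} contains the examples, including those of Theorem~\ref{th:contractible}.

\section{Scalar curvature and Urysohn width}\label{se:curvature}

The curvature hypothesis is used only through the following two theorems, both from recent preprints. The first is the second half of Gromov's critical rate of decay conjecture \cite[Section 3.6.1]{Gro23}.

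\begin{theorem}[\cite{WZ26}]\label{th:WZ}
Let $M$ be a complete $n$-manifold, $n\geq3$, of positive scalar curvature with at most $C$-quadratic decay for some $C>\frac{n-1}{n}$. Then $M$ admits a complete metric of uniformly positive scalar curvature.
\end{theorem}

\begin{theorem}[\cite{OAI26}]\label{th:OAI}
For each $n\geq4$ there is a constant $w_n$ such that every complete $n$-manifold $N$ with $\scal\geq1$ satisfies $\UW_{n-2}(N)\leq w_n$.
\end{theorem}

Apply Theorem~\ref{th:WZ}, rescale, and lift the metric to a cover. Theorem~\ref{th:OAI} then gives the following.

\begin{proposition}\label{pr:width}
A manifold as in Theorem~\ref{th:obstruction} has a complete metric for which all its connected covers have finite Urysohn $(n-2)$-width.
\end{proposition}

A proper map of degree one is surjective on fundamental groups. Hence the cover $\hat M$ of Theorem~\ref{th:general} is connected, and Theorem~\ref{th:obstruction} follows from Proposition~\ref{pr:width} and Theorem~\ref{th:general}.

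\section{Urysohn width and cohomology with compact supports}\label{se:cohomology}

Throughout this section, $f:M\to A$ is as in Theorem~\ref{th:general}. After a proper homotopy, $f$ is smooth. Fix a complete metric on $A$. Let $\tilde A$ be the universal cover, and write $\tilde K$ for the full preimage in $\tilde A$ of a subset $K\subset A$. The lift $\hat f:\hat M\to\tilde A$ is a proper map of degree one between oriented manifolds. We write $U(Z,r)$ for the closed $r$-neighbourhood of $Z$. Coefficients are integers.

The space $\tilde A$ need not be uniformly contractible, but it is so near each $\tilde K$ with $K$ compact.

\begin{lemma}\label{le:uniform}
For every compact $K\subset A$ and every $r>0$, there is $\rho(r)\geq r$ such that the following hold for all finite simplicial complexes $P$ of dimension at most $n$.
\begin{enumerate}
\item A map from the vertices of $P$ to $\tilde K$ which sends adjacent vertices to points at distance at most $r$ extends to a map $P\to\tilde A$ sending simplices to sets of diameter at most $\rho(r)$.
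\item If $u:P\to\tilde K$ and $v:P\to\tilde A$ are continuous maps at distance at most $r$, they are joined by a homotopy whose tracks have diameter at most $\rho(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $s$, the deck group acts cocompactly on $U(\tilde K,s)$. Since $\tilde A$ is contractible, there is $s'$ such that every ball of radius $s$ centred in $U(\tilde K,s)$ contracts inside the concentric ball of radius $s'$. For (1), use this to extend the map over one skeleton at a time. For (2), subdivide $P$ until $u$ and $v$ send simplices to sets of diameter at most $1$, and extend in the same way over the cells of $P\times[0,1]$. At most $n+1$ steps are needed in each case.
\end{proof}

For $k>n-2$, the next proof is Gromov's classical argument bounding the width of a uniformly contractible manifold from below; compare \cite{Gro83}. We gain the degree $k=n-2$ by observing that a cochain of top degree on a subcomplex is still a cocycle after extension by zero.

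\begin{proposition}\label{pr:vanishing}
Every compact set $K\subset A$ is contained in a compact domain $L$ such that the restriction map $H^k_c(\tilde L)\to H^k_c(\tilde K)$ is zero for all $k\geq n-2$.
\end{proposition}

\begin{proof}
We may enlarge $K$, so assume that it is a smooth compact domain whose boundary is transverse to $f$. Then $E=\hat f^{-1}(\tilde K)$ is a smooth closed domain of $\hat M$. Since $f$ is proper, $E\subset p^{-1}(B(x,R_0))$ for some $R_0$. As $c<1$, condition \eqref{eq:width} provides $R$ and $D$ such that the set $Z=p^{-1}(B(x,R))$ satisfies
\[
\UW_{n-2}(Z)<D<R-R_0.
\]
In particular, $U(E,D)$ lies in the interior of $Z$.

The differential of $\hat f$ is bounded on $U(E,2D)$. So there is $r_0$ such that points of $E$ at distance at most $2D$ have images at distance at most $r_0$. Put $r_1=\rho(r_0+\rho(r_0))$, and choose a compact domain $L$ with $\tilde L\supset U(\tilde K,r_1)$.

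Let $a\in H^k_c(\tilde L)$ with $k\geq n-2$. Represent it by a class in $H^k(\tilde L,\tilde L-S)$, also denoted by $a$, where $S$ is compact. Since $\hat f$ is proper, there is a closed ball $B(z,t)\subset\hat M$ such that
\begin{equation}\label{eq:far}
d(\hat f(y),S)>r_1\qquad\text{for all }y\notin B(z,t).
\end{equation}

\smallskip
\emph{Step 1: factorisation through a nerve.}
Triangulate $\hat M$ with $E$ as a subcomplex, and choose a compact subpolyhedron $X$ with
\[
U(E,D)\cap B(z,t+3D)\subset X\subset Z.
\]
There is a map from $X$ to an $(n-2)$-complex whose fibres have diameter less than $D$. Since $X$ is compact, the preimages of small enough open sets also have diameter less than $D$. Therefore $X$ has a finite open cover $\{O_i\}$ of multiplicity at most $n-1$ by sets of diameter less than $D$.

Let $P$ be the nerve of this cover, so that $\dim P\leq n-2$. Let $\psi:X\to P$ be the map given by a subordinate partition of unity. Consider two subcomplexes of $P$:
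\begin{itemize}
\item the nerve $P_E$ of the cover $\{O_i\cap E\}$ of $X\cap E$;
\item the subcomplex $P_\infty\subset P_E$ spanned by the vertices $O_i$ of $P_E$ which are disjoint from $B(z,t)$.
\end{itemize}
Send each vertex $O_i$ of $P_E$ to a point of $\hat f(O_i\cap E)$. By Lemma~\ref{le:uniform}, this extends to a map $g:P_E\to\tilde L$ sending simplices to sets of diameter at most $\rho(r_0)$. On $X\cap E$, the maps $\hat f$ and $g\circ\psi$ are at distance at most $r_0+\rho(r_0)$. Hence they are homotopic in $\tilde L$ with tracks of diameter at most $r_1$.

By \eqref{eq:far}, the set $g(P_\infty)$ misses $S$. So do the tracks of the points of $Y=(X\cap E)-B(z,t+2D)$. Moreover, $\psi(Y)\subset P_\infty$. Thus $g^*a\in H^k(P_E,P_\infty)$ is defined, and
\begin{equation}\label{eq:factor}
\hat f^*a=\psi^*g^*a\quad\text{in}\quad H^k(X\cap E,Y)\cong H^k\big(E,E-B(z,t+2D)\big).
\end{equation}

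\smallskip
\emph{Step 2: extension to $\hat M$.}
If $k>n-2$, then $g^*a=0$, and \eqref{eq:factor} gives $\hat f^*a=0$ in $H^k_c(E)$.

Suppose $k=n-2$. Represent $g^*a$ by a simplicial cochain on $P_E$ vanishing on $P_\infty$, and extend it by zero to a cochain $\omega$ on $P$. It is a cocycle, because $P$ has no simplices of dimension $k+1$. Let $T\subset X$ be the preimage under $\psi$ of the union of the closed $k$-simplices on which $\omega\neq0$. Then $T$ is compact, and $\psi^*\omega$ defines a class in $H^k(X,X-T)$.

Each of these simplices belongs to $P_E$ and not to $P_\infty$. Therefore every point of $T$ lies at distance less than $D$ from $E$, and less than $t+2D$ from $z$. So $T$ is contained in the interior of $X$ in $\hat M$. By excision, $\psi^*\omega$ defines a class $b\in H^{n-2}_c(\hat M)$. By \eqref{eq:factor}, its restriction to $E$ is $\hat f^*a\in H^{n-2}_c(E)$.

\smallskip
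\emph{Step 3: duality.}
The proper map $\hat f:(E,\partial E)\to(\tilde K,\partial\tilde K)$ has degree one. Capping with the locally finite fundamental classes gives
\begin{equation}\label{eq:cap}
a|_{\tilde K}\frown[\tilde K]=\hat f_*\big(\hat f^*a\frown[E]\big)
\end{equation}
in $H_{n-k}(\tilde K,\partial\tilde K)=H_{n-k}(\tilde A,\tilde A-\intt\tilde K)$. For $k>n-2$ the right-hand side is zero. For $k=n-2$, the class $\hat f^*a\frown[E]$ is the image of $b\frown[\hat M]\in H_2(\hat M)$ in $H_2(\hat M,\hat M-\intt E)$. The right-hand side of \eqref{eq:cap} is then the image of
\[
\hat f_*(b\frown[\hat M])\in H_2(\tilde A)=0.
\]
In both cases, Poincar\'e--Lefschetz duality gives $a|_{\tilde K}=0$.
\end{proof}

\begin{remark}
When $M=A$ is an open orientable $4$-manifold satisfying the curvature hypothesis of Theorem~\ref{th:obstruction}, the conclusion of Proposition~\ref{pr:vanishing} can be reached without Section~\ref{se:curvature}. By \cite{Che25}, there are arbitrarily large compact domains $K$ whose boundary admits positive scalar curvature. By Perelman's work, each component of $\partial K$ has a free product of finite and infinite cyclic groups as fundamental group. Since $M$ is aspherical and $\pi_1(M)$ is torsion-free, the inclusion $\partial K\to L$ factors up to homotopy through a graph when $L$ is large. So for $k\geq2$, every $a\in H^k_c(\tilde L)$ vanishes on $\partial\tilde K$, and $a|_{\tilde K}$ extends to a class of $H^k_c(\tilde M)$. This group is zero for $k=2,3$, and $H^4_c(\tilde K)=0$.
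\end{remark}

\section{Compact supports and homological dimension}\label{se:dimension}

Let $A$ be a triangulated aspherical $n$-manifold with fundamental group $G$, and let $K_1\subset K_2\subset\cdots$ be an exhaustion by finite subcomplexes. The simplicial chain complex $C_*$ of $\tilde A$ is a free resolution of $\Z$ over $\Z G$. It is the union of the finitely generated free subcomplexes $C_*(j)=C_*(\tilde K_j)$. The dual complex $C^*(j)=\Hom_{\Z G}(C_*(j),\Z G)$ computes $H^*_c(\tilde K_j)$.

\begin{lemma}\label{le:flat}
Suppose that $\hd(G)\leq d$. For each $j$ there is a $\Z G$-linear map $\theta_j:C_d\to\partial C_{d+1}$ which is the identity on $\partial C_{d+1}(j)$.
\end{lemma}

\begin{proof}
The module $F=C_d/\partial C_{d+1}$ is flat, since $\Tor_1(F,\Lambda)=H_{d+1}(G;\Lambda)=0$ for every $\Lambda$. By Villamayor's criterion \cite[Theorem 4.23]{Lam99}, if the quotient of a free module by a submodule $N$ is flat, then any finite subset of $N$ is fixed pointwise by some homomorphism from the free module to $N$. Apply this to a finite generating set of $\partial C_{d+1}(j)$.
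\end{proof}

\begin{proposition}\label{pr:algebra}
For an integer $d\geq0$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\hd(G)\leq d$.
\item[(b)] For each $j$ there is $l\geq j$ such that the inclusion $C_*(j)\to C_*(l)$ is chain homotopic over $\Z G$ to a map which vanishes in degrees greater than $d$.
\item[(c)] Every compact set $K\subset A$ lies in a compact set $L$ such that $H^k_c(\tilde L)\to H^k_c(\tilde K)$ is zero for all $k>d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (a). Define a map $C_*(j)\to C_*$ to be the inclusion in degrees less than $d$, to be $1-\theta_j$ in degree $d$, and to be zero in higher degrees. By Lemma~\ref{le:flat}, it is a chain map which agrees with the inclusion on $H_0$. Since $C_*(j)$ is free and $C_*$ is a resolution, the two maps are chain homotopic. By finite generation, the map and the homotopy take values in some $C_*(l)$. This proves (b).

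Condition (b) implies (c) by dualising. It implies (a) because $H_*(G;\Lambda)$ is the direct limit of the groups $H_*(C_*(j)\otimes_{\Z G}\Lambda)$.

Assume (c). After passing to a subsequence, each restriction $C^*(i+1)\to C^*(i)$ is zero on cohomology in degrees greater than $d$. Consider a cochain map $u:C^*(l)\to C^*(i+1)$ which vanishes in degrees greater than $q$, where $q>d$. Let $v:C^*(i+1)\to C^*(i)$ be the restriction. In degree $q$, the map $u$ takes values in the cocycles, so $vu$ takes values in the coboundaries. As $C^q(l)$ is free, there is a linear map $s:C^q(l)\to C^{q-1}(i)$ with $\delta s=vu$. Set $s=0$ in the other degrees. Then $vu-\delta s-s\delta$ is homotopic to $vu$ and vanishes in degrees greater than $q-1$.

Start with the identity of $C^*(j+n)$, which vanishes in degrees greater than $n$, and repeat this step. We find that the restriction $C^*(j+n)\to C^*(j)$ is homotopic to a map vanishing in degrees greater than $d$. All the modules are finitely generated and free, so dualising gives (b).
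\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:general} and~\ref{th:obstruction}]
Proposition~\ref{pr:vanishing} is condition (c) for $d=n-3$. This proves Theorem~\ref{th:general}. We saw in Section~\ref{se:curvature} that Theorem~\ref{th:obstruction} follows.
\end{proof}

\section{Simple connectedness at infinity and exhaustion by handlebodies}\label{se:exhaustion}

We now turn to the converse. A \emph{neighbourhood of infinity} is a subset with relatively compact complement.

\begin{lemma}\label{le:onto}
Let $M$ be an aspherical $n$-manifold with $\hd(\pi_1(M))\leq n-2$. Then $M$ has exactly one end, and $\pi_1(N)\to\pi_1(M)$ is onto for every path-connected neighbourhood of infinity $N$.
\end{lemma}

\begin{proof}
The manifold is not closed, since $H_n(M;\Z/2)=0$. For a compact domain $K$, duality and the contractibility of $\tilde M$ give
\[
H^{n-1}_c(\tilde K)\cong H_1(\tilde M,\tilde M-\tilde K)\cong\tilde H_0(\tilde M-\tilde K).
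\]
By Proposition~\ref{pr:algebra}, there is a compact domain $L\supset K$ such that $\tilde M-\tilde L$ lies in a single component of $\tilde M-\tilde K$. In particular $M$ has one end. Now take $K\supset M-N$. One path component of $\tilde N$ contains the nonempty invariant set $\tilde M-\tilde L$, so it is preserved by the whole deck group. This is equivalent to the surjectivity of $\pi_1(N)\to\pi_1(M)$.
\end{proof}

The next step plays the role of the localised compression in \cite{BGS24}. It uses the disc trading of Browder--Levine--Livesay \cite{BLL65} and Siebenmann \cite{Sie65}.

\begin{lemma}\label{le:iso}
Let $M$ be as in Lemma~\ref{le:onto}, with $n\geq5$, and suppose that $M$ is simply connected at infinity on contractible curves. Then every compact set $K$ is disjoint from a connected open neighbourhood of infinity $O$ such that the pair $(M,O)$ is $2$-connected.
\end{lemma}

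\begin{proof}
Choose a connected closed neighbourhood of infinity $N\subset M-K$, with smooth compact boundary, such that loops of $N$ which are contractible in $M$ are contractible in $M-K$. Up to homotopy, $M$ is obtained from $N$ by attaching finitely many cells. So $\pi_1(M)$ is obtained from $\pi_1(N)$ by adding finitely many generators and relations. By Lemma~\ref{le:onto}, the new generators can be eliminated. Hence the kernel of $\pi_1(N)\to\pi_1(M)$ is normally generated by finitely many loops $\gamma_1,\dots,\gamma_m$.

Removing tubular neighbourhoods of properly embedded arcs from $N$ does not change its fundamental group. We may therefore assume that the $\gamma_i$ are disjoint embedded loops in $\partial N$. Since $n\geq5$, they bound disjoint embedded discs in $M-K$, transverse to $\partial N$.

Take an innermost circle of intersection of one of these discs with $\partial N$, counting the boundary circle, and let $\Delta$ be the subdisc that it bounds. If $\Delta\subset N$, remove a thin neighbourhood of $\Delta$ from $N$. This does not change $\pi_1(N)$, because $\Delta$ has codimension at least $3$. Otherwise, add a thin neighbourhood of $\Delta$ to $N$. This attaches a $2$-handle, and replaces $\pi_1(N)$ by a quotient. In both cases the circle becomes trivial in the fundamental group, and it disappears from the intersection.

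After finitely many steps, we obtain a connected neighbourhood of infinity $N'\subset M-K$. Its fundamental group is a quotient of $\pi_1(N)$, compatibly with the maps to $\pi_1(M)$, in which all the $\gamma_i$ are trivial. Thus $\pi_1(N')\to\pi_1(M)$ is an isomorphism. Since $\pi_2(M)=0$, the set $O=\intt N'$ has the required property.
\end{proof}

We use Stallings' engulfing theorem \cite{Sta62}; see \cite{CMY64} for the smooth version.

\begin{theorem}[Engulfing]\label{th:engulfing}
Let $O$ be an open subset of a smoothly triangulated $n$-manifold $M$ such that $(M,O)$ is $k$-connected, where $k\leq n-3$. Let $P$ be a subcomplex of dimension at most $k$ with $P-O$ compact. Then there is a compactly supported diffeomorphism $h$ of $M$ such that $P\subset h(O)$.
\end{theorem}

\begin{proposition}\label{pr:exhaustion}
Let $M$ be an aspherical $n$-manifold with $n\geq5$ and $\hd(\pi_1(M))\leq n-3$. If $M$ is simply connected at infinity on contractible curves, then it is an increasing union of thin handlebodies.
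\end{proposition}

\begin{proof}
It suffices to enclose any compact set $K$ in the interior of a thin handlebody. Take $O$ from Lemma~\ref{le:iso}, and apply Theorem~\ref{th:engulfing} to the $2$-skeleton $P$ of a smooth triangulation. Then $h(K)$ is a compact subset of $M-P$. Now $M-P$ is an open regular neighbourhood of the dual $(n-3)$-skeleton. So $h(K)$ lies in the interior of a smooth regular neighbourhood $V$ of a finite subcomplex of this skeleton; see \cite{Hir62}. The manifold $V$ has one handle of index $i$ for each $i$-simplex of the subcomplex. Hence $h^{-1}(V)$ is a thin handlebody containing $K$ in its interior.
\end{proof}

\section{Exhaustion by handlebodies up to homotopy}\label{se:homotopy}

Without a hypothesis at infinity, we change the manifold. A neighbourhood of the $(n-3)$-skeleton of $M$ is an increasing union of thin handlebodies, but its universal cover has homology in degree $n-3$. We remove this homology by changing the way each handlebody is embedded in the next.

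\begin{proposition}\label{pr:homotopy}
Let $M$ be an aspherical $n$-manifold with $n\geq5$ and $\hd(\pi_1(M))\leq n-3$. Then $M$ is homotopy equivalent to an increasing union of thin handlebodies of dimension $n$.
\end{proposition}

\begin{proof}
Put $d=n-3\geq2$, and use the notation of Section~\ref{se:dimension} with $A=M$. Choose the $K_j$ connected. Lemma~\ref{le:flat} gives, for a lift $\tilde\sigma$ of each $d$-simplex $\sigma$ of $K_j$, a finite expression
\begin{equation}\label{eq:theta}
\theta_j(\tilde\sigma)=\sum_i\pm\,\partial\tilde\tau_i,
\end{equation}
where the $\tilde\tau_i$ are $(d+1)$-simplices of $\tilde M$. Choosing the $K_j$ inductively, we may assume that all the $\tilde\tau_i$ lie in the component of $\tilde K_{j+1}$ which contains $\tilde\sigma$.

Let $V_j$ be a smooth regular neighbourhood of the $d$-skeleton of $K_j$, with $V_j\subset\intt V_{j+1}$. It is a thin handlebody, and the handle chain complex of $\tilde V_j$ is the part of $C_*(j)$ in degrees at most $d$. Each $(d+1)$-simplex $\tau$ of $K_{j+1}$ gives an embedded $d$-sphere $S_\tau\subset\partial V_{j+1}$. This sphere represents $\partial\tau$ and bounds an embedded disc in $M-\intt V_{j+1}$.

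\smallskip
\emph{Claim. There is an embedding $e_j:V_j\to\intt V_{j+1}$ which is the inclusion on the handles of index less than $d$, and which induces $1-\theta_j$ on $C_d(j)$.}
\smallskip

Start with the inclusion, and treat the terms of \eqref{eq:theta} one at a time. Let $\tau$ be the projection of $\tilde\tau_i$. Push $S_\tau$ slightly into $V_{j+1}$, keeping it away from the current image of $V_j$. Join the core disc of the handle $\sigma$ to this sphere by an embedded arc in $V_{j+1}$, whose lift runs from the handle $\tilde\sigma$ to the sphere corresponding to $\tilde\tau_i$. All the cores have codimension at least $3$, so the arc may be chosen to miss the other handles, and to meet the core of $\sigma$ and the sphere only at its endpoints.

Replace the core of $\sigma$ by its connected sum with the sphere along this arc. Either orientation of the sphere can be used, since the codimension is at least $2$. The new core lies in $\intt V_{j+1}$, and its interior misses the other handles. It is isotopic in $M$ to the old core, relative to a neighbourhood of its boundary, by pushing across the disc bounded by $S_\tau$. So the normal framing near the boundary extends over the new core, and we can thicken it to a narrow handle. This is a new embedding of $V_j$. It changes the image of $\tilde\sigma$ by $\mp\partial\tilde\tau_i$ and leaves the other handles unchanged. The claim follows after finitely many steps.

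\smallskip
Let $M'$ be the direct limit of the embeddings $e_j$. It is an $n$-manifold and an increasing union of thin handlebodies. Since $d\geq2$, we have $\pi_1(V_j)=\pi_1(K_j)$, and $e_j$ agrees with the inclusion on the handles of index $0$ and $1$. Hence $\pi_1(M')=\varinjlim\pi_1(K_j)=G$, and the universal cover of $M'$ is the direct limit of the $\tilde V_j$.

For $i<d$, the map induced by $e_j$ on $H_i(\tilde V_j)=H_i(\tilde K_j)$ is that of the inclusion. So $H_i(\tilde M')=H_i(\tilde M)$ in these degrees. There is no homology in degrees $i>d$.

A class in $H_d(\tilde V_j)$ is a cycle $\zeta\in C_d(j)$. Since $\tilde M$ is acyclic, $\zeta\in\partial C_{d+1}(l)$ for some $l\geq j$. Its image in $H_d(\tilde V_l)$ differs from $\zeta$ by an element of $\partial C_{d+1}(l)$, so this image also lies in $\partial C_{d+1}(l)$. It is therefore killed by $1-\theta_l$, and $H_d(\tilde M')=0$.

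Thus $\tilde M'$ is contractible. Both $M$ and $M'$ are aspherical with fundamental group $G$, so they are homotopy equivalent.
\end{proof}

\section{The surgery theorem for nested handlebodies}\label{se:surgery}

Metrics on open manifolds have been built by surgery since \cite{BW99}; for recent constructions, see \cite{Das26,CJJ26,Che26}. In our situation, $V_{j+1}$ need not be obtained from $V_j$ by attaching handles of index at most $n-3$. We get around this by performing surgeries in the interior of the handlebodies, instead of on their boundaries.

We use two classical facts.
\begin{enumerate}
\item[(i)] A thin handlebody has a metric of positive scalar curvature which is a product near the boundary \cite{Gaj87,Car88}.
\item[(ii)] Let $N$ be a compact manifold, possibly disconnected and with boundary, with $\scal>1$. Any surgery of codimension at least $3$ in the interior of $N$ gives a manifold with a metric satisfying $\scal>1$, and unchanged outside a prescribed neighbourhood of the surgery sphere \cite{GL80}. See \cite[Theorem 3.1]{BD02} for the preservation of the lower bound.
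\end{enumerate}
Call a metric on a compact manifold \emph{collared} if $\scal>1$ and the boundary has a product collar of length greater than $1$. By (i), every thin handlebody has a collared metric: rescale, then lengthen the collar.

\begin{proposition}\label{pr:cobordism}
Let $V$ and $V'$ be thin handlebodies of dimension $n$ with collared metrics, and let $e:V\to\intt V'$ be any smooth embedding. Then $V'-e(\intt V)$ has a collared metric which induces the given metrics on $\partial V$ and $\partial V'$.
\end{proposition}

\begin{proof}
After an isotopy, $e(V)$ misses the collar of $V'$. Let $V_0\subset V$ be a shrunken copy of $V$ which misses the collar of $V$. Attach $V_0\times[0,1]$ to the top face of $(V\sqcup V')\times[0,1]$, identifying its two ends with $V_0\subset V$ and $e(V_0)\subset V'$. The top face becomes
\[
(V-\intt V_0)\ \cup\ (\partial V_0\times[0,1])\ \cup\ (V'-e(\intt V_0)).
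\]
The first two pieces are products, so this manifold is diffeomorphic to $V'-e(\intt V)$.

Each handle $D^i\times D^{n-i}$ of $V_0$ contributes a handle $(D^i\times[0,1])\times D^{n-i}$ of index $i+1$ to the attachment. Hence the new top face is obtained from $V\sqcup V'$ by finitely many surgeries on spheres of dimension $i\leq n-3$, all disjoint from the two collars. Fact (ii) gives the metric.
\end{proof}

\begin{theorem}\label{th:surgery}
The following $n$-manifolds admit complete metrics with $\scal>1$:
\begin{enumerate}
\item every increasing union of thin handlebodies;
\item the complement $\Sp^n-\bigcap_jV_j$ of a sequence of thin handlebodies $V_j\subset\Sp^n$ with $V_{j+1}\subset\intt V_j$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a collared metric on each $V_j$. In the first case, the manifold is the union of $V_1$ and the cobordisms $V_{j+1}-\intt V_j$. In the second case, choose a ball $V_0\subset\Sp^n$ containing $V_1$ in its interior, with a collared metric. The manifold is then the union of the complementary ball, which is a copy of $V_0$, and the cobordisms $V_j-\intt V_{j+1}$ for $j\geq0$.

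In both cases, Proposition~\ref{pr:cobordism} gives collared metrics on the pieces which match along their boundaries. They define a smooth metric with $\scal>1$. A path leaving every compact set crosses infinitely many disjoint collars of length $1$, so this metric is complete.
\end{proof}

\section{Proof of the classification theorem}\label{se:proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Uniformly positive scalar curvature has at most $C$-quadratic decay for every $C$, so (2) implies (1). A manifold homotopy equivalent to $M$ is aspherical with the same fundamental group. Applying Theorem~\ref{th:obstruction} to its identity map shows that (1) implies (3). Proposition~\ref{pr:homotopy} shows that (3) implies (4), and Theorem~\ref{th:surgery} shows that (4) implies (2). For the last assertion, use Proposition~\ref{pr:exhaustion} in place of Proposition~\ref{pr:homotopy}.
\end{proof}

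\begin{proof}[Proof of Corollary~\ref{co:product}]
The condition is necessary by Theorem~\ref{th:obstruction}. Suppose that it holds. By Lemma~\ref{le:onto}, there are arbitrarily large compact sets $K\subset N$ such that $N-K$ is connected and $\pi_1(N-K)\to\pi_1(N)$ is onto. By van Kampen's theorem, the complement of $K\times[-t,t]$ in $N\times\R$ has fundamental group
\[
\pi_1(N)*_{\pi_1(N-K)}\pi_1(N)\cong\pi_1(N\times\R).
\]
So $N\times\R$ is simply connected at infinity on contractible curves, and the last assertion of Theorem~\ref{th:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:four}]
Theorem~\ref{th:obstruction} gives $\hd(\pi_1(M))\leq1$, and this bound passes to subgroups. If $H$ is a finitely presented subgroup, its augmentation ideal is flat and finitely presented over $\Z H$, hence projective. So $H$ has cohomological dimension at most one, and it is free by Stallings' theorem \cite{Sta68}.

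Conversely, a countable locally free group $G$ is an increasing union of finitely generated free groups $F_j$. Let $V_j$ be an orientable $4$-dimensional handlebody with handles of index $0$ and $1$, and with fundamental group $F_j$. By general position, the inclusion $F_j\subset F_{j+1}$ is induced by an embedding of the core graph of $V_j$ in $\intt V_{j+1}$. By orientability, this extends to an embedding of $V_j$. The direct limit is aspherical with fundamental group $G$, and Theorem~\ref{th:surgery} provides the metric.
\end{proof}

\section{Optimality and contractible examples}\label{se:examples}

The manifold $\R^2\times\T^{n-2}$ is aspherical, and its fundamental group has homological dimension $n-2$. By \cite{Che25}, it has a complete metric of positive scalar curvature with at most $C$-quadratic decay for every $C<\frac{n-1}{n}$. So the constant in Theorems~\ref{th:main} and~\ref{th:obstruction} is optimal.

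Now give $\R^2$ a metric with a cylindrical end, and take the product with a flat torus. The projection of the universal cover onto $\R^{n-2}$ shows that
\[
\UW_{n-2}\big(p^{-1}(B(x,R))\big)\leq R+O(1).
\]
Hence Theorem~\ref{th:general} fails for every $c>1$.

The manifolds of Theorem~\ref{th:contractible} are complements in $\Sp^n$ of acyclic compact sets modelled on the continuum of Case--Chamberlin \cite{CC60}. The idea of obtaining contractible manifolds as complements of acyclic sets goes back to Whitehead and Newman.

\begin{proof}[Proof of Theorem~\ref{th:contractible}]
Let $F$ be the free group on two generators $u,v$, and let $I$ be a nonempty set of integers $i\geq5$. For $j\geq1$, let $\mathcal N_j$ be the finite set of normal subgroups $N\subset F$ such that $F/N$ is an alternating group $A_i$ with $5\leq i\leq j$. These quotients are simple and non-abelian. So $F$ maps onto the perfect group $\prod_{N\in\mathcal N_j}F/N$, and hence so does $[F,F]$.

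We can therefore choose a homomorphism $\varphi_j:F\to[F,F]\subset F$ as follows. Modulo $N\in\mathcal N_j$ with $F/N\cong A_i$, the pair $(\varphi_j(u),\varphi_j(v))$ equals $(u,v)$ if $i\in I$, and equals $(1,1)$ otherwise. Thus, for every epimorphism $\chi:F\to A_i$ with $5\leq i\leq j$,
\begin{equation}\label{eq:chi}
\chi\circ\varphi_j=
\begin{cases}
\chi&\text{if }i\in I,\\
1&\text{if }i\notin I.
\end{cases}
\end{equation}

Choose regular neighbourhoods $V_j\subset\Sp^n$ of wedges of two circles, such that $V_{j+1}\subset\intt V_j$ and this inclusion induces $\varphi_j$. Put $X=\bigcap_jV_j$ and $M_I=\Sp^n-X$. By Theorem~\ref{th:surgery}, the manifold $M_I$ has a complete metric with $\scal>1$.

The manifold $M_I$ is the increasing union of the open sets $\Sp^n-V_j$. These are simply connected, because a graph has codimension at least $3$. By Alexander duality, their reduced homology is concentrated in degree $n-2$, where it equals $H^1(V_j)$. The inclusions induce the maps $\varphi_j^*$, which vanish because $\varphi_j(F)\subset[F,F]$. So $M_I$ is simply connected and acyclic, hence contractible.

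The sets $O_j=\intt V_j-X$ form a cofinal system of connected neighbourhoods of infinity. Each is the increasing union of the sets $\intt V_j-V_l$ for $l>j$. By general position again, $\pi_1(O_j)=\pi_1(V_j)=F$, and the inclusion $O_{j+1}\subset O_j$ induces $\varphi_j$.

Consider the following property of an integer $i\geq5$: some connected open neighbourhood of infinity $O$ admits a homomorphism $\pi_1(O)\to A_i$ which remains onto on every smaller connected open neighbourhood of infinity. By \eqref{eq:chi}, this property holds exactly when $i\in I$. So the homeomorphism type of $M_I$ determines $I$, for which there is a continuum of choices. Since $I$ is nonempty, $M_I$ is not simply connected at infinity.
\end{proof}

\end{document}
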